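\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bw}{\mathbf w}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Correlation functions with arbitrary boundary conditions:\\ the ground states of the XXX and XXZ spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all ground states of the infinite XXZ spin-1/2 chain in zero field, for every anisotropy $\Delta>-1$. There is exactly one if $-1<\Delta\le1$, a range which contains the XXX antiferromagnet, and there are exactly two pure ones if $\Delta>1$. No symmetry of the state is assumed. It follows that the zero-temperature correlation functions of the XXX chain converge to the known multiple integrals for any boundary conditions, integrable or not. Niccoli, Pei and Terras obtained this limit for quasi-periodic chains, under a hypothesis on the Bethe roots. We first prove that every ground state is invariant under the higher conserved charges. We deduce that it has period two and that its correlation functions satisfy the reduced qKZ equation. We finally show that these functions are determined by the magnetization of one site.
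\end{abstract}

\section{Introduction}

This paper deals with the dependence of the zero-temperature correlation functions of the spin-1/2 Heisenberg chain on the boundary conditions. We consider the XXZ chain in zero field, with signs chosen so that $\Delta=1$ is the XXX antiferromagnet.

Multiple integral representations for these functions were found in infinite volume by the vertex operator method \cite{JMMN,JM}, and for the periodic chain by the algebraic Bethe Ansatz \cite{KMT}. The condensation of Bethe roots on which the second derivation rests was proved in \cite{Koz}. By Separation of Variables, Niccoli, Pei and Terras \cite{NPT} arrived at the same integrals for the XXX chain with a non-diagonal twist. Their argument supposes that the ground state of the twisted chain is described by real Bethe roots with the usual density. The method was later applied to open chains with constrained boundary fields \cite{Nic,NT}. Each of these computations concerns one integrable family of boundary conditions.

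To treat all boundary conditions at once, one has to classify the ground states of the infinite system in the sense of local stability \cite{BR}. This has been done for $\Delta\le-1$ (see \cite{KN}), for $\Delta=0$ \cite{AM}, and for sufficiently large $\Delta$ \cite{Mat}. For every $\Delta>1$ there are at least two ground states \cite{ADW}. For $-1<\Delta\le1$ the ground state has long been expected to be unique, and this is the hypothesis under which Affleck and Lieb proved the absence of a gap \cite{AL}. The closest results that we know are probabilistic. The loop model associated with $\Delta=1$ has a unique Gibbs measure \cite{DLM}. Ryan \cite{Ryan} recently showed that the periodic ground states converge to an extremal state for $-1/2\le\Delta\le1$, and that several other finite-volume states have the same limit for $0\le\Delta\le1$. He records uniqueness as a conjecture, proved only at $\Delta=0$.

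We prove this conjecture on the whole interval $-1<\Delta\le1$, and we show that there are exactly two pure ground states for every $\Delta>1$ (Theorem~\ref{main}). At $\Delta=1$ the unique state is given by the multiple integrals (Theorem~\ref{integrals}). The thermodynamic limit obtained in \cite{NPT} therefore holds without any hypothesis on Bethe roots, and the twist can be replaced by an arbitrary boundary interaction (section~\ref{sec-bc}).

The proof has three steps. Analyticity of the transfer matrix lets us bound every higher charge by the energy, and a virial argument then shows that any ground state is invariant under these charges. Next, a weak limit of transfer matrices exists in the representation of the state. Continuing it to the crossing point gives periodicity and a difference equation for the correlation functions. Finally, we prove a vanishing theorem for this equation.

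Several ingredients are borrowed. The normalization of the $R$-matrix is that of the inversion relation method \cite{Bax}. Lemma~\ref{decay} is an operator norm version of the quasi-locality estimates of \cite{IMP}. The difference equation is the reduced qKZ equation of \cite{BJMST}, which has been used to characterize correlation functions in \cite{BJMST,AK}. The use of distant translates in Proposition~\ref{continuation} adapts the classical argument for the additivity of the spectrum in quantum field theory. The Bethe Ansatz enters the classification only through the value of the energy per site.

The model is defined in section~\ref{sec-model}, and its monodromy matrix is studied in section~\ref{sec-mon}. The first two steps occupy section~\ref{sec-GS} and the third one section~\ref{sec-cor}. The main theorems are proved in section~\ref{sec-main} and applied to finite chains in section~\ref{sec-bc}.

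\section{The infinite XXZ model}\label{sec-model}

Let $V=\mathbb C^2$, and let $\sigma^1,\sigma^2,\sigma^3$ be the Pauli matrices. The formal Hamiltonian is
\begin{equation}
H=\sum_{n\in\mathbb Z}\mathsf h_{n,n+1},\qquad
\mathsf h=\sigma^1\otimes\sigma^1+\sigma^2\otimes\sigma^2+\Delta(\sigma^3\otimes\sigma^3-1).
\end{equation}
Let $\fA$ be the norm closure of the algebra of local operators, and $\tau$ the shift by one site to the right. A \emph{ground state} is a state $\omega$ on $\fA$ such that
\begin{equation}\label{gs}
\omega(A^*[H,A])\ge0\qquad\text{for all local }A.
\end{equation}

We use the following standard facts \cite{BR}. The ground states form a non-empty weak-$*$ compact convex set whose extreme points are pure. The GNS representation $(\mathcal H,\Omega)$ of a pure ground state is separable and irreducible. It carries a self-adjoint $H_\omega\ge0$ with $\Omega\in\ker H_\omega$ and $H_\omega A\xi=[H,A]\xi$ for $\xi\in\ker H_\omega$ and local $A$. Every unit vector of $\ker H_\omega$ thus defines a ground state. If $B_L$ is a bounded sequence whose supports escape to infinity, its weak limit points are scalars; in particular $\omega(AB_L)-\omega(A)\omega(B_L)\to0$ (clustering).

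Uniqueness at $\Delta=0$ is proved in \cite{AM}, so we assume that $\Delta>-1$ and $\Delta\ne0$. Write $\Delta=\cos\gamma$ with $\gamma\in[0,\pi)$ or $\gamma\in i(0,\infty)$, and set
\[
[z]=\frac{\sin\gamma z}{\sin\gamma},\qquad \nu=\frac{\gamma}{\sin\gamma},\qquad
s=\begin{cases}1/2&\text{if }\Delta>0,\\ (\pi/\gamma-1)/2&\text{if }\Delta<0,\end{cases}
\]
with $[z]=z$ and $\nu=1$ when $\gamma=0$. Let $\cZ$ be the set of zeros of $[z]$. It contains neither $\pm1$ nor $\pm2$, and each of its elements is either imaginary or real of modulus greater than one. We denote by $\Sigma$ the strip $0\le\Re z\le1$.

The lowest energy per site of the periodic chain converges to \cite{YY,Koz}
\begin{equation}\label{energy}
e_\infty=-\int_{\mathbb R}\frac{d\lambda}{\cosh(\pi\lambda)\,[\frac12+i\lambda][\frac12-i\lambda]}.
\end{equation}
We put $h=\frac\nu2(\mathsf h-e_\infty)$ and $h_n=h_{n,n+1}$, and from now on $H=\sum_nh_n$. The lowest eigenvalue of $h_1+\dots+h_L$ is superadditive in $L$ and is $o(L)$, so it is non-positive. Hence the lowest eigenvalue of any periodic chain built from $h$ is at most $\|h\|$.

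The $R$-matrix of the model is
\begin{equation}
R(z)=\begin{pmatrix}[1-z]&0&0&0\\0&-[z]&1&0\\0&1&-[z]&0\\0&0&0&[1-z]\end{pmatrix}.
\end{equation}
It satisfies the Yang--Baxter equation and commutes with the permutation $P=R(0)$. Let $P^-=(1-P)/2$. For $E\in\End V$ let $E^\theta=\tr E-E$. The map $\theta$ is an isometric, trace-preserving, involutive anti-automorphism. On a tensor product it will always act on the first factor. We have
\begin{gather}
R(z)R(-z)=[1-z][1+z],\qquad R(z)^\theta=-R(1-z),\label{Rprop}\\
R(1)=-2P^-,\qquad P^-R(-1)=0,\qquad \det R(z)=-[1-z]^3[1+z].\notag
\end{gather}

\begin{lemma}\label{norm}
There is a scalar function $\varphi$, holomorphic for $-s<\Re z<1+s$ and bounded by $e^{C(1+|\Im z|)}$ on $\Sigma$, such that $S=\varphi R$ satisfies $S(0)=P$, $PS'(0)=-h$ and, for $|\Re z|<s$,
\begin{equation}\label{Sprop}
S(z)^*=S(\bar z),\qquad S(z)S(-z)=1,\qquad S(z+1)^\theta=-S(z)^{-1}.
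\end{equation}
\end{lemma}

\begin{proof}
Define $\log|\varphi|$ on $\Sigma$ as the Poisson integral of the boundary values $-\log|[1-iy]|$ at the points $iy$ and $1+iy$, and take $\varphi>0$ on the real segment from $0$ to $1$. Then $\varphi(1-z)=\varphi(z)=\overline{\varphi(\bar z)}$. The function $\kappa(z)=[1-z]\varphi(z)$ has no zeros for $0\le\Re z<1$ and is unimodular on $i\mathbb R$. It extends by reflection to $|\Re z|<1$, with $\kappa(z)\kappa(-z)=1$. This gives the continuation of $\varphi$ and \eqref{Sprop}.

Since $\kappa(z)\kappa(z-1)=[1-z]/[z]$, the function $\psi=\kappa'/\kappa$ satisfies $\psi(z)+\psi(z-1)=-\nu/([z][1-z])$. It grows at most linearly for $|\Re z|\le1/2$. Integrating $\pi\psi(z)/\sin\pi z$ around this strip gives $\kappa'(0)=\nu e_\infty/2$. The derivative of $PR(z)/[1-z]$ at $0$ is $-\nu\mathsf h/2$, so $PS'(0)=-h$.
\end{proof}

\section{The monodromy matrix in infinite volume}\label{sec-mon}

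Let $V_0,V_1,\dots$ be auxiliary copies of $V$, distinct from the sites of the chain. For an interval $I=[a,b]$ define
\[
T_I(z)=S_{0a}(z)\cdots S_{0b}(z),\qquad t_I(z)=\tr_0T_I(z).
\]
By \eqref{Sprop}, $T_I(z)$ is unitary for imaginary $z$, and $T_I(z+1)^\theta=(-1)^{|I|}T_I(z)^{-1}$.

\begin{lemma}\label{bound}
Let $X(z)$ be obtained from the product $T_I(z)$ by inserting a matrix $E\in\End V_0$ at $k\ge0$ places. Then $\|\tr_0X(z)\|\le2\|E\|^k$ on $\Sigma$.
\end{lemma}

\begin{proof}
On $\Re z=0$ the operator $X(z)$ is a product of unitaries and of $k$ copies of $E$. On $\Re z=1$ the same holds for $X(z)^\theta$, with $E^\theta$ in place of $E$. The Phragm\'en--Lindel\"of principle gives the bound inside the strip.
\end{proof}

In particular $T_I(z)$ is bounded on $\Sigma$, uniformly in $I$.

\begin{lemma}\label{decay}
Let $N^I_z(E)$ be the part of $T_I(z)^{-1}E_0T_I(z)$ that is traceless on $V_0$. For $|\Re z|<s$,
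\[
\|N^I_z(E)\|\le C\|E\|\,|\tan(\pi z/4s)|^{|I|}.
\]
\end{lemma}

\begin{proof}
Let $(e_1,e_2,e_3)=(\sigma^+,\sigma^3,\sigma^-)$. Modulo operators that act trivially on $V_0$, we have $R(z)^{-1}(e_j\otimes1)R(z)=\sum_ie_i\otimes M_{ij}(z)$, where
\begin{equation}\label{M}
M(z)=\frac{[z]}{[1-z][1+z]}
\begin{pmatrix}
\operatorname{diag}(-[1+z],[1-z])&2\sigma^-&0\\
\Delta\sigma^+&-[z]&-\Delta\sigma^-\\
0&-2\sigma^+&\operatorname{diag}([1-z],-[1+z])
\end{pmatrix}.
\end{equation}
So $N^I_z$ is given by a product of $|I|$ such matrices, one for each site.

On $\mathbb C^3\otimes V$, the large matrix in \eqref{M} splits into two blocks $-[1+z]$ of size one and two blocks of size two. A constant rescaling of $e_2$ brings the latter to the form
\[
\begin{pmatrix}[1-z]&\pm\sqrt{2|\Delta|}\\ \pm\sgn\Delta\sqrt{2|\Delta|}&-[z]\end{pmatrix}.
\]
On the line $\Re z=s\sgn\Delta$ we have $\overline{[z]}=\sgn\Delta\,[1-z]$ and $\overline{[1+z]}=\sgn\Delta\,[2-z]$. Together with $[1+z][2-z]=[z][1-z]+2\Delta$, this shows that the rescaled $M(z)$ is unitary there. Hence $\|N^I_z(E)\|\le C\|E\|$ on this line, and also on the opposite one because $N^I_z(E)^*=N^I_{-\bar z}(E^*)$. Between the two lines $N^I_z$ is holomorphic and bounded, and it vanishes to order $|I|$ at $0$. Since $\tan(\pi z/4s)$ maps this strip onto the unit disc, the Schwarz lemma concludes the proof.
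\end{proof}

Adding one site to the right of $I$ changes $T_I^{-1}E_0T_I$ only through $N_z^I(E)$. Therefore, for local $A$ and with $\chi=S^{-1}S'$, the limits
\begin{gather*}
\Phi_z(E)=\lim_{b\to\infty}T_{[1,b]}(z)^{-1}E_0\,T_{[1,b]}(z),\qquad
\beta_z(A)=\lim_{I\uparrow\mathbb Z}T_I(z)^{-1}A\,T_I(z),\\
q_n(z)=\lim_{b\to\infty}T_{[n+1,b]}(z)^{-1}\chi_{0n}(z)\,T_{[n+1,b]}(z)
\end{gather*}
exist in norm, belong to $\fA$, and are holomorphic for $|\Re z|<s$. We have $\beta_0=\tau$ and $q_n(0)=-h_n$, and $\beta_z$ commutes with $\tau$. For imaginary $z$, the map $\beta_z$ extends to an automorphism of $\fA$. Its inverse is the limit of $T_IAT_I^{-1}$, which exists by reflection of the chain. The Yang--Baxter equation shows that these automorphisms commute with each other.

The Taylor coefficients of $\beta_z(A)$ at $0$ are local, and the coefficient $q_{n,k}$ of $z^k$ in $q_n(z)$ is supported in $[n,n+k+1]$. Differentiating $T_I^{-1}AT_I$ gives the identity of formal power series
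\begin{equation}\label{flow}
\partial_z\beta_z(A)=\sum_n[\beta_z(A),q_n(z)].
\end{equation}
Differentiating the Yang--Baxter equation gives Sutherland's relation \cite{Sut}, $[h_{12},S_{01}S_{02}]=S_{01}'S_{02}-S_{01}S_{02}'$, that is,
\begin{equation}\label{suth}
(S_{01}S_{02})^{-1}h_{12}\,S_{01}S_{02}=h_{12}+S_{02}^{-1}\chi_{01}S_{02}-\chi_{02}.
\end{equation}
It implies
\begin{equation}\label{current}
\beta_z(h_n)=h_n+q_n(z)-q_{n+1}(z).
\end{equation}

For imaginary $z,w_1,\dots,w_k$ we define recursively
\[
\Phi_{z,\bw}(E\otimes X)=\Phi_z(E)\,\beta_z(\Phi_\bw(X)),\qquad \bw=(w_1,\dots,w_k).
\]
Then $\Phi_{z_1,\dots,z_m}(X)$ is the limit of $\mathbf T^{-1}X\mathbf T$, where $\mathbf T=T_m(z_m)\cdots T_1(z_1)$ is a product of monodromy matrices on $[1,b]$ with auxiliary spaces $V_m,\dots,V_1$. It is thus a $*$-homomorphism from $\End V^{\otimes m}$ to $\fA$, continuous in the parameters. When all the parameters vanish, it places $X$ on the sites $1,\dots,m$. If each parameter carries its own space, the Yang--Baxter equation gives
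\begin{equation}\label{exchange}
\Phi_{\dots,z_j,z_i,\dots}(X)=\Phi_{\dots,z_i,z_j,\dots}\big(R_{ij}(z_i-z_j)XR_{ij}(z_i-z_j)^{-1}\big).
\end{equation}
The image $\fA(z_1,\dots,z_m)$ is therefore independent of the order of the parameters; for the empty list it is $\mathbb C$. The algebra $\fA(z,\bw)$ contains both $\beta_z(\fA(\bw))$ and $\fA(\bw)$. More precisely, if $z$ carries $V_0$,
\begin{equation}\label{move}
\Phi_\bw(X)=\Phi_{z,\bw}(\cR X\cR^{-1}),\qquad \cR=\cR(z)=R_{01}(z-w_1)\cdots R_{0k}(z-w_k).
\end{equation}
Applying $\Phi_{w,w,z}$ to \eqref{suth} at the point $z-w$, and using \eqref{exchange}, we also obtain
\begin{equation}\label{current2}
\beta_z(\Phi_{w,w}(h))=\Phi_{w,w}(h)+q-\beta_w(q),\qquad q=\Phi_{w,z}(\chi(z-w))\in\fA(w,z).
\end{equation}

\section{Description of the ground states}\label{sec-GS}

In this section $\omega$ is a pure ground state, and $I=[a,b]=[1-L,L]$ with $L$ large. Constants do not depend on $I$.

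\subsection{Invariance under the conserved charges}

The operators $t_I(z)$ commute, $t_I(0)$ is the cyclic shift of $I$, and $t_I(z+1)=t_I(-\bar z)^*=\tr_0T_I(z)^{-1}$. They have therefore a common orthonormal eigenbasis. The map $E\mapsto T_I^{-1}E_0T_I$ fixes $1$, and its trace over $\End V_0$ is $t_I(z+1)t_I(z)$. By Lemma~\ref{decay},
\begin{equation}\label{inversion}
\|t_I(-\bar z)^*t_I(z)-1\|\le C|\tan(\pi z/4s)|^{|I|}.
\end{equation}

Put $u_I(z)=t_I(0)^{-1}t_I(z)$, and let $Q^I_k$ be the coefficient of $z^k$ in $t_I^{-1}t_I'$. In the derivative $t_I^{-1}t_I'$, the term coming from the site $a$ equals $q_a(z)+O(z^{|I|-1})$, and the other terms are its cyclic translates. So $Q_k^I$ is the sum of the cyclic translates of $q_{a,k}$. In particular $H_I=-Q_0^I$ is the periodic Hamiltonian. For $A$ supported in $I$ we have
\begin{equation}\label{bdry}
[H,A]=[H_I+J_I,A],\qquad J_I=h_{a-1}+h_b-h_{b,a}.
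\end{equation}

\begin{lemma}\label{charges}
For a unit vector $\xi\in\ker H_\omega$, and for $z\in\Sigma$ with $|z|\le s/4$,
\[
\|Q^I_k\xi\|+\|(Q_k^I)^*\xi\|\le C_k,\qquad \|u_I(z)\xi-\xi\|\le C|z|.
\]
\end{lemma}

\begin{proof}
We first bound the energy (compare \cite{AKL}). Let $\hat H=H_I-\min\operatorname{spec}H_I$, and let $(\psi_j)_{j\ge0}$ be an orthonormal basis of $V^{\otimes I}$ with $\hat H\psi_0=0$. For $A_j=|\psi_0\rangle\langle\psi_j|\hat H^{1/2}$ we have $\sum_jA_j^*A_j=\hat H$ and
\[
\sum_jA_j^*[H,A_j]=-\hat H^2+\sum_jA_j^*J_IA_j-\hat HJ_I .
\]
Condition \eqref{gs} in the state $\xi$ gives $\|\hat H\xi\|^2\le2\|J_I\|\,\|\hat H\xi\|$, so $\|\hat H\xi\|\le6\|h\|$.

Now take a common eigenvector, with eigenvalues $\Lambda(z)$ for $t_I(z)$ and $\hat e$ for $\hat H$. Let $r=s/2$. By \eqref{inversion}, $|\Lambda(z)\Lambda(-\bar z)|\ge1/2$ for $|z|\le r$. By Lemma~\ref{bound}, $|\Lambda|\le2$ on the right half of this disc, and hence $|\Lambda|\ge1/4$ on the left half. Write $\log(\Lambda(z)/\Lambda(0))=\sum_{k\ge1}\ell_kz^k$ and $\ell_0=0$. The number $-\ell_1$ is the eigenvalue of $H_I$, so $-\ell_1\le\hat e+\|h\|$. The function
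\[
\alpha\longmapsto\log4-\cos\alpha\,\log|\Lambda(re^{i\alpha})|
\]
is non-negative, with mean $\log4-r\ell_1/2$. For $k\ge1$ its $k$-th Fourier coefficient is $-(r^{k-1}\ell_{k-1}+r^{k+1}\ell_{k+1})/4$, and its modulus is at most the mean. It follows that
\[
r^k|\ell_k|\le Ck(1+\hat e)\qquad(k\ge1).
\]
The eigenvalue of $Q^I_k$ is $(k+1)\ell_{k+1}$, and $|\Lambda(z)/\Lambda(0)-1|\le2|\sum_k\ell_kz^k|$ on the right half-disc. Both estimates now follow from the bound on $\|\hat H\xi\|$.
\end{proof}

\begin{prop}\label{invariance}
For local $A$ and $|\Re z|<s$, one has $\omega(\beta_z(A))=\omega(\tau(A))$.
\end{prop}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $\ker H_\omega$. We prove by induction on $k$ that
\begin{equation}\label{ind}
\Pi\beta_z(A)\Pi=\Pi\tau(A)\Pi+O(z^{k+1})\qquad\text{for all local }A.
\end{equation}
This is clear for $k=0$. By \eqref{flow}, to pass from $k$ to $k+1$ it is enough to show that
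\begin{equation}\label{virial}
\sum_n\Pi[q_{n,j},B]\Pi=0\qquad\text{for all local }B\text{ and }0\le j\le k.
\end{equation}
For $j=0$ this holds because $q_{n,0}=-h_n$.

Let $1\le j\le k$. By \eqref{current} and \eqref{ind} with $A=h_n$, the operator $\Pi q_{n,j}\Pi$ does not depend on $n$. Letting $n\to\infty$, we see that it equals $c\Pi$ for a scalar $c$. The two operators
\[
B_I=Q^I_j-\sum_{n\in I}q_{n,j},\qquad [H,Q_j^I]=[J_I,Q^I_j]
\]
are uniformly bounded and supported near the ends of $I$. Along a subsequence they converge weakly to scalars $c_1$ and $c_2$. We have $\Pi Q^I_j\Pi=c|I|\Pi+\Pi B_I\Pi$, so $c=0$ by Lemma~\ref{charges}.

Let $0\ne\xi\in\ker H_\omega$. The vectors $Q^I_j\xi$ are bounded. Any weak limit point $\zeta$ along the subsequence satisfies $\Pi\zeta=c_1\xi$ and, since $H_\omega$ is closed, $H_\omega\zeta=c_2\xi$. Pairing the last equation with $\xi$ gives $c_2=0$. Hence $\zeta=\Pi\zeta=c_1\xi$. Thus $Q^I_j\xi\to c_1\xi$ weakly, and in the same way $(Q^I_j)^*\xi\to\bar c_1\xi$. Consequently $\langle\xi,[Q^I_j,B]\xi'\rangle\to0$ for $\xi,\xi'\in\ker H_\omega$. For large $I$ this commutator equals $\sum_n[q_{n,j},B]$, which proves \eqref{virial}.

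So \eqref{ind} holds for all $k$, and the proposition follows by analyticity.
\end{proof}

\subsection{Continuation to the crossing point}

\begin{prop}\label{continuation}
One has $\omega\circ\tau^2=\omega$. Moreover, for $A,B\in\fA$ and $E\in\End V$, the function
\[
G(z)=\omega\big(\beta_z(A)\,\Phi_z(E)\,B\big),\qquad z\in i\mathbb R,
\]
has a continuous extension to $\Sigma$ which is holomorphic in the interior. It satisfies $|G|\le\|A\|\|E\|\|B\|$ and
\begin{equation}\label{cross}
G(z+1)=\omega\circ\tau\big(A\,\Phi_z(E^\theta)\,\beta_z(B)\big),\qquad z\in i\mathbb R.
\end{equation}
\end{prop}

\begin{proof}
By density we may take $A$ and $B$ local. By Lemma~\ref{bound} and Montel's theorem, we can fix a subsequence along which $u_I(z)$ converges weakly to a bounded holomorphic function $u(z)$ on the open strip.

We have $At_I=\tr_0(T_I\cdot T_I^{-1}AT_I)$ and $t_I(z+1)A=\tr_0(T_I^{-1}AT_I\cdot T_I^{-1})$, where $T_I=T_I(z)$. Also $t_I(0)^{-1}Xt_I(0)\to\tau(X)$ for all $X\in\fA$. Hence
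\begin{alignat}{2}
\tau(A)\,u(z)&=u(z)\,\beta_z(A),&\qquad 0<{}&\Re z<s,\label{int1}\\
u(z+1)\,A&=\tau\beta_z(A)\,u(z+1),&\qquad -s<{}&\Re z<0.\label{int2}
\end{alignat}
Relation \eqref{int1} passes to the boundary values $u(iy)$, which exist for almost every $y$. By Proposition~\ref{invariance}, the map $\beta_{iy}(A)\Omega\mapsto\tau(A)\Omega$ defines a unitary operator which fixes $\Omega$ and satisfies the same relation. By irreducibility, $u(iy)$ is a multiple of it. Since a bounded holomorphic function is determined by its boundary values,
\[
u(z)\Omega=c(z)\Omega,\qquad u(z)^*\Omega=\overline{c(z)}\,\Omega
\]
throughout the strip. By Lemma~\ref{charges}, $c(z)\to1$ as $z\to0$, so $c\not\equiv0$. Taking the expectation of \eqref{int2} gives $\omega(A)=\omega(\tau\beta_z(A))=\omega(\tau^2(A))$.

For $n_1<\dots<n_k$ consider
\[
\Gamma_I(z)=\omega\Big(t_I(0)^{-1}A\,\tr_0\big(T_{[a,n_1]}E_0T_{[n_1+1,n_2]}E_0\cdots E_0T_{[n_k+1,b]}\big)B\Big).
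\]
It is bounded by $2\|A\|\|B\|\|E\|^k$ on $\Sigma$. The product under the trace equals $T_I\prod_iT_{[n_i+1,b]}^{-1}E_0T_{[n_i+1,b]}$. Therefore, for $0<\Re z<s$,
\begin{equation}\label{Gamma}
\Gamma_I(z)\longrightarrow c(z)\,\omega\Big(\beta_z(A)\prod_{i=1}^k\tau^{n_i}(\Phi_z(E))\,B\Big).
\end{equation}
By Vitali's theorem $\Gamma_I$ converges on the whole open strip.

For $k=1$ and $n_1=0$, this shows that $cG$ has a holomorphic continuation, so that $G$ is meromorphic in the strip. In this case, for $-s<\Re z<0$, crossing turns the trace at $z+1$ into
\[
\tr_0\big(T_{[1,b]}(z)^{-1}E_0^\theta\,T_{[1,b]}(z)\cdot T_I(z)^{-1}\big).
\]
Hence $\Gamma_I(z+1)$ tends to $c(z+1)$ times the right-hand side of \eqref{cross}. So $G$ is continuous up to both boundary lines and \eqref{cross} holds.

It remains to bound $G$, which will also remove its poles. In \eqref{Gamma} take $n_i=2ip$, replace $A$ and $B$ by $\prod_i\tau^{n_i}(A)$ and $\prod_i\tau^{n_i}(B)$, and let $p\to\infty$. By clustering and periodicity, the right-hand side tends to $c(z)G(z)^k$ for $0<\Re z<s$. By Vitali's theorem again,
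\[
|c(z)|\,|G(z)|^k\le2(\|A\|\|E\|\|B\|)^k
\]
in the whole open strip. Letting $k\to\infty$ gives the bound wherever $c(z)\ne0$, and hence everywhere.
\end{proof}

\section{Inhomogeneous correlation functions}\label{sec-cor}

Let $\mathcal G$ be the complex linear span of the pure ground states. In this section $\delta\in\mathcal G$ satisfies $\delta\circ\tau=\varepsilon\delta$ with $\varepsilon=\pm1$, so that $\delta\circ\beta_z=\varepsilon\delta$ for imaginary $z$. For $B\in\fA$ and $m\ge1$, we say that $(\delta,B)$ \emph{has order} $m$ if, for all imaginary $z$ and $\bw=(w_1,\dots,w_{m-1})$,
\begin{enumerate}
\item[(a)] $\delta(AB)=0$ for $A\in\fA(\bw)$;
\item[(b)] $\delta(A\,\beta_z(B))=\delta(AB)$ for $A\in\fA(z,\bw)$.
\end{enumerate}
These conditions imply
\begin{enumerate}
\item[(c)] $\delta(\beta_z(A)B)=\delta(\beta_z(AB))=0$ for $A\in\fA(\bw)$.
\end{enumerate}
We shall eventually take $B=1$, for which (b) is empty. General $B$ is needed for an induction on $m$.

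\subsection{Functional equations}

Fix imaginary $w_1,\dots,w_{m-1}$ with $w_i-w_j\notin\cZ$ for $i\ne j$. Let $W=V_1\otimes\dots\otimes V_{m-1}$ and $d(z)=\prod_j[z-w_j]$, and let $\cR$ be as in \eqref{move}. Define $f(z)\in\End(V_0\otimes W)$ by
\[
\av Z_z=\tr(f(z)Z)=\delta(\Phi_{z,\bw}(Z)B),\qquad z\in i\mathbb R.
\]
Below, $E$ acts on $V_0$ and $X$ acts on $W$.

\begin{lemma}\label{qkz}
Assume (b). Then $f$ extends to a meromorphic function on $\mathbb C$ which is regular and bounded on $\Sigma$, and $\cR^{-1}f$ is regular for $0\le\Re z<1$. The function $f$ satisfies the following three equivalent equations, where $\cR=\cR(z)$:
\begin{align}
\av{EX}_{z+1}&=\varepsilon\av{\cR X\cR^{-1}E^\theta}_z,\label{up}\\
\av{EX}_{z-1}&=\varepsilon\av{E^\theta\,\cR X\cR^{-1}}_z,\label{down}\\
\big(\cR(z+1)^{-1}f(z+1)\big)^\theta&=\varepsilon\,\frac{f(z)\cR(z)}{d(z+1)d(z-1)}.\label{matrix}
\end{align}
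If $m=1$, then $f$ is constant. If (a) also holds, then
\begin{equation}\label{null}
\av X_z=\av{\cR X\cR^{-1}}_z=0.
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{continuation} with $A=\Phi_\bw(X)$. It continues $f$ to $\Sigma$. By (b) and \eqref{move}, equation \eqref{cross} becomes \eqref{up} on the imaginary axis. The equivalence of the three equations follows from the identity $\tr_0(Z_1E^\theta Z_2)=\tr_0(Z_1^\theta Z_2^\theta E)$ and from
\[
(\cR(z)^{-1})^\theta=\frac{\cR(z+1)}{d(z+1)d(z-1)},
\]
which is a consequence of \eqref{Rprop}. Equations \eqref{up} and \eqref{down}, with Morera's theorem, extend $f$ meromorphically to $\mathbb C$. Being bounded on $\Sigma$, it has no pole there. If $m=1$, it is entire, bounded and $2$-periodic, hence constant. Equation \eqref{null} restates (c) and (a).

Finally, apply Proposition~\ref{continuation} with $\Phi_\bw(X)B$ in place of $B$. It shows that $\cR X\cR^{-1}f$ has no pole in the open strip, for every $X$. Suppose that $\cR^{-1}f$ has a pole at $\zeta$ with $0<\Re\zeta<1$, and let $Y\ne0$ be its leading coefficient. Then $\cR(\zeta)XY=0$ for all $X$, so $\dim\ker\cR(\zeta)\ge\dim W$. But at most one factor of $\cR(\zeta)$ is singular, and its determinant has a simple zero. So $\dim\ker\cR(\zeta)\le\frac12\dim W$, a contradiction. On the imaginary axis $\cR$ is invertible.
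\end{proof}

The next lemma controls the poles generated by iterating these equations. Write $\cR=R_{01}(z-w_1)\widetilde\cR$. For $X'\in\End(V_2\otimes\dots\otimes V_{m-1})$ put
\[
X''(z)=P_{01}\widetilde\cR X'\widetilde\cR^{-1}P_{01}\in\End W.
\]

\begin{lemma}\label{local}
Let $f$ be any meromorphic solution of \eqref{up} and \eqref{null}, with either sign $\varepsilon$. Suppose that $f$ has at most a simple pole at $\zeta\in w_j+\cZ$, with residue $\rho$. If $\rho=0$, then $f$ is regular and vanishes at $\zeta\pm1$. Moreover, $f\cR$ is regular and vanishes at $\zeta+1$ in each of the following cases:
\begin{enumerate}
\item[(i)] $j=1$, $\zeta=w_1$, and $\tr(\rho\,X''(w_1)h_{01})=0$ for all $X'$;
\item[(ii)] $\cR^{-1}f$ is regular at $\zeta-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Yang--Baxter equation, permuting the $w_i$ amounts to a conjugation on $W$ which does not depend on $z$. For $\gamma\neq0$ we also have $R(z+\pi/\gamma)=-\sigma^3_0R(z)\sigma_0^3$. So we may assume that $j=1$ and $\zeta=w_1=0$. The matrix $\widetilde\cR$ is invertible at $0$. Write $\av Z_{\rm res}=\tr(\rho Z)$.

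At $z=0$ we have $E_0\cR=\cR E_1$. The arguments on the right of \eqref{up} and \eqref{down} are then of the form $\cR X\cR^{-1}$. By \eqref{null}, $f$ is regular at $\pm1$, and it vanishes there if $\rho=0$.

Let $\check R=PR_{01}(z)=\varphi(z)^{-1}(1-zh_{01}+O(z^2))$. Since $\cR X'\cR^{-1}=\check RX''\check R^{-1}$, the two relations \eqref{null} give
\[
\av{h_{01}X''}_{\rm res}=\av{X''h_{01}}_{\rm res}=:r(X').
\]
We now use the identities $4P^-_{01}=\sum_{\mu=0}^3(\sigma_0^\mu)^\theta\sigma_1^\mu$ and $\sum_\mu\sigma_1^\mu Z\sigma^\mu_1=2\tr_1Z$, where $\sigma^0=1$. For $F\in\End V_1$, equations \eqref{up} and \eqref{down} yield
\begin{align*}
\av{P^-_{01}FX'}_{z+1}&=\tfrac\varepsilon2\,\av{\check RX''F'}_z,\qquad F'=P\tr_1(F\check R^{-1})P\in\End V_1,\\
\av{P^-_{01}X'}_{z-1}&=\tfrac\varepsilon2\,(1+[1-z])\,\av{X''\check R^{-1}}_z .
\end{align*}
At $z=0$ we have $F'=\tr F$. Since $\av{X''F'}_z=\av{X''}_z=0$, letting $z\to0$ gives
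\begin{equation}\label{pm}
\av{P^-_{01}FX'}_1=-\tfrac\varepsilon2\tr(F)\,r(X'),\qquad \av{P^-_{01}X'}_{-1}=\varepsilon\,r(X').
\end{equation}
In case (i), $r=0$ by assumption. In case (ii), $P^-_{01}f(-1)=0$ because $P^-R(-1)=0$, so $r=0$ by the second relation in \eqref{pm}. The operators $P^-_{01}FX'$ span $P^-_{01}\End(V_0\otimes W)$, so the first relation gives $f(1)P^-_{01}=0$. As $R(1)=-2P^-$, this proves the lemma.
\end{proof}

\subsection{A vanishing theorem}

Two further lemmas will give condition (i) of Lemma~\ref{local}.

\begin{lemma}\label{two}
If $(\delta,B)$ has order $2$, then $\delta(\Phi_{w,w}(h)B)=0$ for imaginary $w$.
\end{lemma}

\begin{proof}
Shift $z$ so that $w_1=w$ becomes $0$. We must show that $\av h_0=0$. Average $f$ over the conjugations by $e^{i\alpha\sigma^3}\otimes e^{i\alpha\sigma^3}$ and $\sigma^1\otimes\sigma^1$. This preserves $\av h_0$ and the conclusions of Lemma~\ref{qkz}, and it makes $f$ commute with $R$. Put $\mathsf x=\av{\sigma_0^+\sigma_1^-+\sigma_0^-\sigma_1^+}_z$ and $\mathsf y=\av{\sigma_0^3\sigma_1^3}_z$. By \eqref{up} and \eqref{M},
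\begin{equation}\label{xy}
\begin{pmatrix}\mathsf x\\ \mathsf y\end{pmatrix}(z+1)=\frac{\varepsilon[z]}{[1-z][1+z]}\begin{pmatrix}[1+z]&\Delta\\2&[z]\end{pmatrix}\begin{pmatrix}\mathsf x\\ \mathsf y\end{pmatrix}(z).
\end{equation}
Consider the function
\[
g(z)=-\frac2\nu\tr\big(R(z)^{-1}f(z)R'(z)\big)=\frac{2\cos(\gamma z)\,\mathsf x(z)+\Delta\,\mathsf y(z)}{[1-z][1+z]}.
\]
It is regular for $0\le\Re z<1$, and $g(0)=2\av h_0/\nu$. Using $[2z+2]+2\Delta=2[z+2]\cos\gamma z$ and $[z]+2\cos\gamma(z+1)=[z+2]$, we obtain from \eqref{xy} that $g(z+1)=-\varepsilon g(z)$. So $g$ is entire.

If $\Delta\le1$, then $g\to0$ as $|\Im z|\to\infty$ in $\Sigma$, and hence $g=0$. If $\Delta>1$, then $f$ has the imaginary period $2\pi/\gamma$, so $g$ is constant. It vanishes if $\varepsilon=1$. If $\varepsilon=-1$, eliminating $\mathsf y$ from \eqref{xy} gives
\[
[z+1]\,\mathsf x(z+1)-[z]\,\mathsf x(z)=-g\,[z][z+1].
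\]
The mean of the left-hand side over a period is zero by Cauchy's theorem. The mean of $[z][z+1]$ is $\Delta/(2\sin^2\gamma)\ne0$. So again $g=0$.
\end{proof}

\begin{lemma}\label{reduce}
Let $(\delta,B)$ have order $m\ge3$, let $w$ be imaginary, and put $B'=\beta_w^{-1}(\Phi_{w,w}(h)B)$. Then $(\delta,B')$ has order $m-2$.
\end{lemma}

\begin{proof}
For every $A\in\fA$,
\begin{equation}\label{Bprime}
\varepsilon\,\delta(AB')=\delta\big(\beta_w(A)\,\Phi_{w,w}(h)\,B\big).
\end{equation}
Let $\bw'$ have $m-3$ entries. If $A\in\fA(\bw')$, then $\beta_w(A)\Phi_{w,w}(h)\in\fA(w,w,\bw')$, so \eqref{Bprime} vanishes by (a). Now let $A\in\fA(z,\bw')$. Then $\beta_w(A)\beta_z(\Phi_{w,w}(h))\in\fA(z,w,w,\bw')$, and (b) gives
\[
\varepsilon\,\delta(A\beta_z(B'))=\delta\big(\beta_w(A)\,\beta_z(\Phi_{w,w}(h))\,\beta_z(B)\big)=\delta\big(\beta_w(A)\,\beta_z(\Phi_{w,w}(h))\,B\big).
\]
By \eqref{current2}, this differs from \eqref{Bprime} by $\delta(\beta_w(A)qB)-\delta(\beta_w(Aq)B)$. Both $\beta_w(A)q$ and $Aq$ belong to $\fA(w,z,\bw')$, so the two terms vanish by (a) and (c).
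\end{proof}

\begin{prop}\label{vanish}
If $(\delta,B)$ has order $m\ge2$, then $\delta(AB)=0$ for all $A\in\fA(z_1,\dots,z_m)$ and all imaginary $z_1,\dots,z_m$.
\end{prop}

\begin{proof}
We argue by induction on $m$. By continuity in $\bw$, it is enough to prove that $f=0$.

\emph{Step 1.} Let $w=w_1$ and $\bw'=(w_2,\dots,w_{m-1})$. By \eqref{move}, $\Phi_{w,w,\bw'}(X''(w))=\beta_w(\Phi_{\bw'}(X'))$. We claim that
\begin{equation}\label{rzero}
\av{X''(w)h_{01}}_w=\delta\big(\beta_w(\Phi_{\bw'}(X'))\,\Phi_{w,w}(h)\,B\big)=0.
\end{equation}
For $m=2$ this is Lemma~\ref{two}. For $m\ge3$ the expression equals $\varepsilon\delta(\Phi_{\bw'}(X')B')$, and $(\delta,B')$ has order $m-2$. If $m\ge4$, it vanishes by the induction hypothesis. If $m=3$, it does not depend on $w_2$, by Lemma~\ref{qkz}. At $w_2=w$ the operator in front of $B$ lies in $\fA(w,w)$, so it vanishes by (a). By \eqref{exchange}, the analogue of \eqref{rzero} holds for every ordering of the $w_j$.

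\emph{Step 2.} Put
\[
\tilde f(z)=\frac{f(z)}{\prod_j\sin\pi(z-w_j)},\qquad U(z)=d(z)\,d(z-1)\,\cR(z)^{-1}\tilde f(z).
\]
The function $\tilde f$ solves \eqref{up} and \eqref{null}, possibly with the other sign. By \eqref{matrix},
\begin{equation}\label{U}
U(z+1)^\theta=\pm\frac{d(z)}{d(z-1)}\,\tilde f(z)\cR(z)=\pm\frac{\cR(z)U(z)\cR(z)}{d(z-1)^2}.
\end{equation}
We show that $U$ is regular for $\Re z\ge0$. It is regular for $0\le\Re z<1$ by Lemma~\ref{qkz}. Moving to the right by unit steps, \eqref{U} can only create a pole at a point $\zeta+2$ with $\zeta\in w_j+\cZ$ and $\Re\zeta\ge-1$. Such a $\zeta$ has $\Re\zeta=0$ or $\Re\zeta>1$, and it is a simple zero of $d$. We already know that $U$ is regular at $\zeta$, and $d(\zeta-1)\ne0$, so $\tilde f$ has at most a simple pole at $\zeta$. By the middle expression in \eqref{U}, it suffices to check that $\tilde f\cR$ vanishes at $\zeta+1$. We apply Lemma~\ref{local} to $\tilde f$.
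\begin{itemize}
\item If $\Re\zeta=0$ and $\zeta\ne w_j$, the residue is zero.
\item If $\zeta=w_j$, the residue is a multiple of $f(w_j)$. After reordering, (i) holds by \eqref{rzero}.
\item If $\Re\zeta>1$, then $U$ is regular at $\zeta-1$ and $d(\zeta-1)d(\zeta-2)\ne0$. So (ii) holds.
\end{itemize}

\emph{Step 3.} For large $|\Im z|$ in $\Sigma$, both $f$ and $d(z-1)\cR(z)^{-1}$ are bounded. Since $\Re\gamma<\pi$, there is therefore $c>0$ such that
\begin{equation}\label{small}
\|U(z)\|\le Ce^{-c|\Im z|},\qquad z\in\Sigma.
\end{equation}
Let $\mu(z)=\log^+(3\|\cR(z)\|^2/|d(z-1)|^2)$. Its integrals over discs of radius one are uniformly bounded. Iterating \eqref{U}, and using $\|Z^\theta\|\le3\|Z\|$, we get
\[
\log\|U(z)\|\le C+\sum_{1\le k\le\Re z}\mu(z-k),\qquad \Re z\ge0.
\]
The function $\log\|U\|$ is subharmonic, so averaging over unit discs gives $\log\|U(z)\|\le C(1+\Re z)$. Thus $e^{-Cz}U(z)$ is bounded and holomorphic in the right half-plane. A non-zero scalar function with these properties has a logarithm which is integrable on the boundary against $dy/(1+y^2)$. By \eqref{small}, every entry of $U$ must vanish, and hence $f=0$.
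\end{proof}

\section{Infinite-size correlation functions}\label{sec-main}

\subsection{Classification of the ground states}

\begin{theorem}\label{main}
For $-1<\Delta\le1$, the infinite XXZ spin-1/2 chain has exactly one ground state $\omega_\Delta$. For $\Delta>1$, it has exactly two pure ground states. They are exchanged by $\tau$, and every ground state is a mixture of them.
\end{theorem}

\begin{proof}
For $\delta\in\mathcal G$ and $\mu=1,2,3$, let $\mathsf m^\mu(\delta)=\delta(\Phi_0(\sigma^\mu))$ be the magnetization of the first site. Apply Lemma~\ref{qkz} with $m=1$ and $B=1$ to $\delta\pm\delta\circ\tau$. It shows that
\begin{equation}\label{stag}
\delta(\Phi_z(\sigma^\mu))=\mathsf m^\mu(\delta)=-\mathsf m^\mu(\delta\circ\tau),\qquad z\in i\mathbb R.
\end{equation}
Suppose that $\delta(1)=0$ and $\mathsf m(\delta)=0$. By \eqref{stag}, the pairs $(\delta\pm\delta\circ\tau,1)$ have order $2$. By Proposition~\ref{vanish}, they have every order. Taking all parameters equal to zero and using periodicity, we obtain $\delta=0$. Hence the map $\delta\mapsto(\delta(1),\mathsf m(\delta))$ is injective on $\mathcal G$.

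Distinct pure ground states $\omega_i$ are linearly independent. Indeed, by periodicity and clustering, a relation $\sum_ic_i\omega_i=0$ implies $\sum_ic_i\omega_i(A)^k=0$ for all $k\ge0$, and we may choose $A$ so that the numbers $\omega_i(A)$ are distinct. So there are at most four pure ground states. The connected group of rotations about the third axis permutes them, and therefore fixes each one. Thus $\mathsf m^1=\mathsf m^2=0$ on $\mathcal G$, and there are at most two pure ground states.

Let $\Delta\le1$. As $z\to i\infty$, the matrix $R(z)/[1-z]$ tends to a diagonal unitary matrix. By \eqref{move} with $\bw=(0)$,
\[
\|\Phi_0(\sigma^3)-\beta_z(\Phi_0(\sigma^3))\|\longrightarrow0.
\]
Hence $\mathsf m^3(\delta)=\mathsf m^3(\delta\circ\tau)$, and $\mathsf m^3=0$ by \eqref{stag}. So there is only one pure ground state.

For $\Delta>1$ there is a ground state with N\'eel order \cite{ADW}, which is not invariant under $\tau$. So there are exactly two pure ground states, and $\tau$ exchanges them. In both cases the Krein--Milman theorem gives all ground states.
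\end{proof}

In particular, the uniqueness hypothesis of \cite{AL} holds for $-1<\Delta\le1$, and the infinite chain has no spectral gap in this range.

\subsection{Multiple integral representation for the XXX chain}

Let $\Delta=1$. Let $\widetilde D_m(z_1,\dots,z_m)\in\End V^{\otimes m}$ be the inhomogeneous density matrix defined by the multiple integrals of \cite{JM,KMT}. It is the vector $h_m(-z_1,\dots,-z_m)$ of \cite{BJMST}, written as a matrix. The following properties are established in \cite[section 2.3]{BJMST}.
\begin{itemize}
\item $\widetilde D_1=1/2$ and $\tr_1\widetilde D_m(z_1,\dots,z_m)=\widetilde D_{m-1}(z_2,\dots,z_m)$.
\item $\widetilde D_m(z,\bw)$ satisfies \eqref{matrix} with $\varepsilon=1$.
\item $\widetilde D_m$ is meromorphic, with poles only at $z_i-z_j\in\mathbb Z\setminus\{0,\pm1\}$. It has a finite limit as $z_1\to\infty$ in a vertical strip.
\end{itemize}

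\begin{theorem}\label{integrals}
The reduced density matrix of $\omega_1$ on $m$ consecutive sites is $\widetilde D_m(0,\dots,0)$.
\end{theorem}

\begin{proof}
We use the uniqueness argument of \cite{BJMST}. Let $D_m(z_1,\dots,z_m)$ be the density matrix of $\omega_1\circ\Phi_{z_1,\dots,z_m}$. Since $\mathsf m(\omega_1)=0$, we have $D_1=1/2$. Suppose that $D_{m-1}=\widetilde D_{m-1}$, and put $f(z)=D_m(z,\bw)-\widetilde D_m(z,\bw)$, with distinct imaginary $w_j$. By Lemma~\ref{qkz}, $f$ is regular and bounded on $\Sigma$ and solves \eqref{up} with $\varepsilon=1$. Also $\tr_0f=0$, which together with \eqref{up} gives \eqref{null}.

The coefficients of \eqref{up} and \eqref{down} have only simple poles, at the points $w_j\pm1$. By Lemma~\ref{local}, $f$ vanishes at these points, so $f$ is entire. For large $|z|$ the equations read $f(z\pm1)=(-1+O(1/z))f(z)$. Hence $f$ has polynomial growth. Being bounded on the imaginary axis, it is constant, and the same relation forces it to be zero. By continuity in $\bw$, $D_m=\widetilde D_m$.
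\end{proof}

\section{Correlation functions with arbitrary boundary conditions}\label{sec-bc}

Let $I_N$ be intervals increasing to $\mathbb Z$, and let $\mathcal K_N$ be finite-dimensional Hilbert spaces. On $V^{\otimes I_N}\otimes\mathcal K_N$ consider
\[
H_N=\sum_{n,\,n+1\in I_N}\mathsf h_{n,n+1}+J_N,
\]
where $J_N$ is any self-adjoint operator acting trivially on the interior sites of $I_N$. It may couple the two ends to each other and to $\mathcal K_N$, and its norm is not restricted.

\begin{cor}\label{bc}
Let $-1<\Delta\le1$, and let $\rho_N$ be states such that $\rho_N(H_N)-\min\operatorname{spec}H_N\to0$. Then $\rho_N(A)\to\omega_\Delta(A)$ for every local $A$.
\end{cor}

\begin{proof}
Put $\hat H_N=H_N-\min\operatorname{spec}H_N$. For a local unitary $U$, the operator $U\hat H_NU^*-\hat H_N$ is independent of $N$ for large $N$. Hence
\[
|\rho_N(U\hat H_N)|^2\le\rho_N(U\hat H_NU^*)\,\rho_N(\hat H_N)\longrightarrow0.
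\]
For local $A$, the operator $A^*A$ is a linear combination of such unitaries. So
\[
\rho_N(A^*[H_N,A])=\rho_N(A^*\hat H_NA)+o(1).
\]
Every limit point of $\rho_N$ therefore satisfies \eqref{gs}, and Theorem~\ref{main} applies.
\end{proof}

This contains the case of the XXX chain on the sites $1,\dots,N$ with $\sigma^\mu_{N+1}=K_1\sigma^\mu_1K_1^{-1}$, studied in \cite{NPT}. If $K$ is unitary, a rotation of the second half of the chain moves the twist to the bond opposite to the sites $1,\dots,m$. By Corollary~\ref{bc} and Theorem~\ref{integrals}, the elementary blocks on these sites converge to the entries of $\widetilde D_m(0,\dots,0)$. This holds for either parity of $N$ and any choice of lowest eigenvectors.

More generally, let $K$ be invertible and diagonalizable, with eigenvalues of equal modulus. Then $K$ is proportional to $gK_0g^{-1}$ with $K_0$ unitary, and $g^{\otimes N}$ transports the left and right eigenvectors of the $K_0$-twisted chain to those of the $K$-twisted chain. By uniqueness, $\omega_1$ is invariant under $SU(2)$, and hence under conjugation of local operators by $GL(2,\mathbb C)$. The limit is therefore again the same.

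\section{Conclusion}

We have shown that the XXZ spin-1/2 chain in zero field has one ground state for $-1<\Delta\le1$ and two pure ground states for $\Delta>1$. Together with the ferromagnetic case \cite{KN}, this settles the classification for every real $\Delta$. For the XXX antiferromagnet, the multiple integrals are the limit of the bulk correlation functions under all boundary conditions.

The proof uses compactness and gives no rate of convergence in Corollary~\ref{bc}. It also relies on the absence of a magnetic field, through the value \eqref{energy} of the energy per site. On the other hand, sections~\ref{sec-mon} and~\ref{sec-GS} use little beyond unitarity, crossing symmetry and Lemma~\ref{decay}. It would be natural to try to extend them to the XYZ chain and to the integrable chains of higher spin.

\end{document}
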